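\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\PP{\mathbb{P}}
\def\ep{\epsilon}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}

\begin{document}
\title[Syzygies of high powers]{Sharp bounds for syzygies of high powers on rational homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that there is an absolute constant $l_0$ such that, for $l\geq l_0$, the $l$-th power of an ample line bundle, twisted by any nef line bundle, satisfies Property $(N_{3l-3})$ on every rational homogeneous variety and Property $(N_{4l-3})$ on every complete flag variety $G/B$. Both bounds are optimal.
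\end{abstract}
\maketitle

\section{Introduction}
This paper is about the number of linear steps in the resolution of a rational homogeneous variety. The ground field is algebraically closed of characteristic $0$.

Let $L$ be a very ample line bundle on a smooth projective variety $X$. Following Green and Lazarsfeld, $L$ has Property $(N_p)$ if its section ring is a quotient of $\mathrm{Sym}\,H^0(L)$ whose $i$-th syzygies have degree $i+1$ for $1\leq i\leq p$. Let $M_L$ be the kernel of $H^0(L)\otimes\cO_X\to L$. When the powers of $L$ have no higher cohomology, $(N_p)$ follows from
\begin{equation}\label{criterion}
H^1(X,\wedge^iM_L\otimes L^{\otimes h})=0\quad\text{for }1\leq i\leq p+1,\ h\geq1
\end{equation}
(see \cite[Proposition 2.5]{AN}).

Green \cite{G2} proved $(N_l)$ for $\cO_{\PP^n}(l)$. Ottaviani and Paoletti \cite{OP} showed that $(N_{3l-2})$ fails for $n\geq2$, $l\geq3$, and conjectured that $(N_{3l-3})$ holds. The cases $l=3,4$ are settled in \cite{Vu,V4}. Fulton asked about the syzygies of arbitrary rational homogeneous varieties \cite[Problem 4.5]{EL}. Write $L=H^{\otimes l}\otimes M$ with $H$ ample and $M$ nef. Manivel \cite{Man} proved $(N_l)$ in type $A$, and Jiang \cite{J} obtained the following theorem, with variants in types $B$, $D$ and $G_2$.

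\begin{theo}[Jiang]
On a rational homogeneous variety $X$ of type $C_n$, $L$ satisfies $(N_p)$ if $l\geq\max\{p,\frac{p+1}{n}+\frac{n-3}{2}\}$, or if $l\geq p$ and $X$ has Picard number at most $2$.
\end{theo}

The best general bound that we know in the literature is $(N_{l+1})$ for $l\geq2$. It follows in all types from the work of Bruns, Conca and R\"omer \cite[Theorem 5.2 and Section 6]{BCR}, because the multi-section rings of $G/P$ are Koszul. Our main result replaces the slope $1$ in these bounds by the optimal one, and gives the optimal constant term.

\begin{theo}\label{main}
There is an absolute constant $l_0$ with the following property. Let $X=G/P$ be any rational homogeneous variety, and let $L=H^{\otimes l}\otimes M$ with $H$ ample, $M$ nef and $l\geq l_0$. Then
\begin{itemize}
\item[(1)] $L$ satisfies Property $(N_{3l-3})$;
\item[(2)] if $P$ is a Borel subgroup, $L$ satisfies Property $(N_{4l-3})$.
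\end{itemize}
\end{theo}

\begin{coro}\label{exact}
Let $H$ be the minimal ample line bundle on $X=G/P$ and let $l\geq l_0$. The largest $p$ for which $H^{\otimes l}$ satisfies $(N_p)$ is
\begin{itemize}
\item[(1)] $3l-3$, if a marked node of the Dynkin diagram is joined to an unmarked node by a simple edge;
\item[(2)] $4l-3$, if $P$ is a Borel subgroup and $G$ has rank at least $3$.
\end{itemize}
\end{coro}

The corollary covers every $G/P$ with $G$ simple of type $A$, $D$ or $E$ and of rank at least $3$. Two questions remain open here. First, $l_0$ does not depend on the type, the rank or $M$, but the value given by our proof is very large. We expect $l\geq3$ to suffice, which would include the whole Ottaviani--Paoletti conjecture. Second, we do not determine the optimal $p$ for the remaining varieties, such as Lagrangian Grassmannians.

The proof starts from a nonlinear syzygy and lowers $L$ by general hyperplanes, until it reaches a syzygy of $\PP^2$ or $\PP^1\times\PP^1$ that cannot exist. Several ingredients are borrowed. Applying Bott's theorem to resolutions of $M_L$ is the method of \cite{Man,J}. The passage from products of projective spaces to $X$ follows \cite{BCR}. The two surfaces are treated by duality and Green's vanishing theorem, as in \cite{OP,GP}. The induction is modelled on Green's proof of Macaulay's theorem \cite{G3}, and Lemma \ref{partition} uses a variant of the exact sequences for matching complexes (compare \cite{Vu}).

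\section{Kernel bundles}
\subsection{Products of projective spaces}
Let $X=G/P$ with $G$ semisimple and simply connected. Let $A_1,\ldots,A_r$ be the line bundles of the marked nodes, which generate the nef cone. Sections 2 and 3 also hold when $r=1$ and $A_1$ is any ample line bundle, a choice that we will use once. Put $U_j=H^0(A_j)$, $\mathsf S=\bigotimes_j\mathrm{Sym}\,U_j$ and $Y=\prod_j\PP(U_j)\supset X$. For $\lambda\in\mathbb Z^r$ put $\cO(\lambda)=\bigotimes A_j^{\otimes\lambda_j}$. We write $\ep_j$ for the unit vectors and $\min\lambda$ for the least coordinate. For $0\neq\lambda\geq0$ let
$$V_\lambda=\mathsf S_\lambda,\qquad M_\lambda=\ker(V_\lambda\otimes\cO\to\cO(\lambda)),\qquad R_j=M_{\ep_j}.$$
We use this notation on both $X$ and $Y$, and the case $X=Y$ is allowed. For $L=\cO_X(\lambda)$, the bundle $M_\lambda$ is the direct sum of $M_L$ and a trivial bundle.

A \emph{product of $k$ kernel bundles} is a tensor product of exterior powers of bundles $M_\lambda$, of total exterior degree $k$. The $\lambda$ that occur are its \emph{degrees}. It is a direct summand of a tensor product $N=M_{\lambda^1}\otimes\cdots\otimes M_{\lambda^k}$. For $I\subset\{1,\ldots,k\}$ we write $M_I=\bigotimes_{a\in I}M_{\lambda^a}$ and $V_I=\bigotimes_{a\in I}V_{\lambda^a}$. Removing the factors one by one, we see that for any vector bundle $\cG$,
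\begin{equation}\label{peel}
\begin{gathered}
H^q(N\otimes\cG)=0\quad\text{provided that}\\
H^q(\cG)=0\ \text{ and }\ H^{q-1}(M_I\otimes\cG(\lambda^a))=0\ \text{ for all }I\text{ and }a\notin I.
\end{gathered}
\end{equation}

For a graded $\mathsf S$-module $F$ and $\beta\in\mathbb Z^r$, multiplication defines a complex with terms
$$\mathsf C^q(N,\beta;F)=\bigoplus_{|I|=q}F_{\beta+\sum_{a\in I}\lambda^a}\otimes V_{I^c}.$$
For $F=\mathsf S$ it is a polynomial functor of the $U_j$. We denote by $\widetilde Y$ the product obtained by enlarging the $U_j$, so that their dimensions are large compared with all the data under consideration. For the enlarged spaces the complex computes $H^q(\widetilde Y,N(\beta))$, and a vanishing there implies the same vanishing of cohomology of the complex for the original $U_j$.

\begin{lem}\label{ambient}
Let $\cG$ be a tensor product of Schur powers of kernel bundles, twisted by some $\cO(\beta)$ with $\beta\geq0$. If $H^{q+p}(\widetilde Y,\cG(-\nu))=0$ for $p\geq1$ and $\nu\geq0$ with $|\nu|\leq2p$, then $H^q(Y,\cG)\to H^q(X,\cG)$ is surjective. Only the $p$ up to the codimension of the multicone over $X$ are needed.
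\end{lem}
\begin{proof}
The ring $\mathsf A=\bigoplus_{\lambda\geq0}H^0(X,\cO(\lambda))$ is Cohen--Macaulay and Koszul (\cite{IM}, \cite[Chapter 3]{BK}). Hence its minimal $\mathsf S$-resolution has $F_0=\mathsf S$, and $F_p$ is a sum of modules $\mathsf S(-\nu)$ with $|\nu|\leq2p$ (Backelin and Kempf, see \cite{ACI}). Nef line bundles on $X$ have no higher cohomology, so $\mathsf C(N,\beta;\mathsf A)$ computes $H^*(X,N(\beta))$. Now use the double complex $\mathsf C(N,\beta;F_\bullet)$, which is equivariant for permutations of equal factors.
\end{proof}

\subsection{The Borel--Weil--Bott theorem}
We call $R_j(\ep_j)$ a \emph{column} of height $1$ in direction $j$. When $X=Y=\PP^n$ and $r=1$ we also allow the column $\wedge^2R_1(1)$, of height $2$. A \emph{coefficient} with \emph{twist} $\beta\geq0$ is a bundle $\cB$ given as the tensor product of $\cO(\beta)$ and any number of columns.

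\begin{lem}\label{bott}
Let $N$ be a product of $k$ kernel bundles, $\cB$ a coefficient with twist $\beta$, and $q\geq1$.
\begin{itemize}
\item[(1)] Suppose that all columns have height $1$ and $H^q(X,N\otimes\cB)\neq0$. Then each factor $M_\lambda$ of $N$ can be assigned an index $j$ with $\lambda_j>0$ so that, if $k_j$ factors are assigned to $j$,
$$\sum_j\max\{k_j-\beta_j,0\}\geq2q.$$
On $\widetilde Y$ this holds for all $\beta\in\mathbb Z^r$.
\item[(2)] If $k\leq\min\beta+q$, then $H^q(X,N\otimes\cB)=0$. On $\PP^n$ we may count $\wedge^2R_1$ as a single factor.
\end{itemize}
\end{lem}
\begin{proof}
(1) Regarding a column as a factor together with a twist does not change the sum, so let $\cB=\cO(\beta)$. We first work on $\widetilde Y$. The Koszul complex of the ideal of a point resolves $M_\lambda$ by the bundles
\begin{equation}\label{koszul}
V_{\lambda-\alpha}\otimes\bigotimes_j\wedge^{\alpha_j}R_j,\qquad0\neq\alpha\leq\lambda,
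\end{equation}
placed in homological degree $|\alpha|-1$. So there are an assignment and integers $p_j\geq0$, with sum $p$, such that $H^{q+p}(\bigotimes_jR_j^{\otimes(k_j+p_j)}(\beta))\neq0$. By Bott's theorem \cite[Section 4.1]{W}, on a large projective space $H^i(S^\mu R(c))\neq0$ with $i\geq1$ forces $\mu_i>c+i\geq0$. Then $|\mu|\geq i(c+i+1)\geq c+2i$. The K\"unneth formula gives $\sum_j\max\{k_j+p_j-\beta_j,0\}\geq2(q+p)$, which implies the claim. On $X$, apply this to a nonzero group $H^{q+p}(\widetilde Y,N(\beta-\nu))$ with $p\geq0$ and $|\nu|\leq2p$, which exists by Lemma \ref{ambient}.

(2) This follows from (1), except on $\PP^n$. There $M_\lambda$ and $\wedge^2R_1$ are $1$-regular and columns are $0$-regular, so $N\otimes\cB$ is $(k-\beta)$-regular.
\end{proof}

\subsection{A result on partitions}
The next lemma is the reason that $l_0$ is independent of $X$. In it the $U_j$ are arbitrary nonzero vector spaces.

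\begin{lem}\label{partition}
Let $d\geq16$ and $\min\beta\geq d/8$. Let $N$ be a tensor product of at most $Kd$ kernel bundles whose degrees satisfy $\min\lambda\geq d/2$. If $S^\mu U_i$ occurs in $H^1(Y,N(\beta))$, then $\mu_1\geq d^2/(32(16K+1))$.
\end{lem}
\begin{proof}
We may assume that $U=U_i$ is large. Let $n$ be the number of rows of $\mu$ and let $W$ have dimension $n$. Replace $U$ by $U\oplus W$ in $\mathsf C(N,\beta;\mathsf S)$, and take the multiplicity space of the $\mathrm{GL}(W)$-module $\det W$. The resulting complex has $S^{\mu-(1^n)}U$ in its $H^1$.

Each term of $\mathsf C$ is a sum of tensor products of symmetric powers. A copy of $\det W$ arises by choosing $n$ of the tensor factors, each of which contributes degree one in $W$. Multiplying two chosen factors kills this copy. So the summands in which the factor from $\mathsf S$ is chosen form a subcomplex, which is a sum of complexes $\mathsf C(M_T,\beta-\ep_i;\mathsf S)$ with $|T^c|=n-1$, tensored with polynomial representations. The quotient is a sum of complexes $\mathsf C(M_T,\beta;\mathsf S)$ with $|T^c|=n$, again tensored with polynomial representations. By the Littlewood--Richardson rule, the $H^1$ of one of these complexes $\mathsf C$ contains $S^{\mu'}U$ with $\mu'\subset\mu$.

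Iterating, we get partitions $\mu=\mu^0\supset\mu^1\supset\cdots$. Here $\mu^s$ has $n_s$ rows and occurs for a product of $k_s$ factors with twist at least $\beta-s\ep_i$, and $k_{s+1}\leq k_s-(n_s-1)$. Since $k_0\leq Kd$, some $s\leq d/16$ has $n_s\leq16K+1$. Lemma \ref{bott} gives $k_s\geq d/16$, so $|\mu^s|\geq d^2/32$. Finally $\mu_1\geq|\mu^s|/n_s$.
\end{proof}

\section{Hyperplane sections}
\subsection{A filtration on products of kernel bundles}
Fix a direction $i$. Write $U=U_i$, $R=R_i$ and $\cG(c)=\cG(c\ep_i)$ for $c\in\mathbb Z$. Let $\check\PP$ be the space of lines in $U$. A nonzero $t\in U$ defines a divisor $D\subset X$, and these form a family $f\colon\cD\to\check\PP$.

We call a vector bundle $\cG$ on $X$ \emph{$k$-transverse} if
$$H^q(X,\cG\otimes S^jR)=0\quad\text{for }q\geq2\text{ and }0\leq j\leq k+1.$$
We have exact sequences
\begin{equation}\label{sym}
0\to S^jR\to S^jU\otimes\cO\to S^{j-1}U\otimes\cO(1)\to0.
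\end{equation}
They show that $\cG$ is $k$-transverse exactly when $H^{\geq2}(\cG)=H^{\geq2}(\cG(1))=0$ and the sheaf
$$\cN(\cG)=\mathrm{coker}\big(H^1(\cG)\otimes\cO_{\check\PP}(-1)\xrightarrow{\ t\ }H^1(\cG(1))\otimes\cO_{\check\PP}\big)$$
has no nonzero map to $\cO_{\check\PP}(j)$ for $j\leq k$. Such a map is a family of linear forms on $H^1(\cG(1))$, polynomial of degree $j$ in $t$, that vanish on $tH^1(\cG)$. When $H^2(\cG)=0$ we have $\cN(\cG)=R^1f_*(\cG(1)|_\cD)$.

Let $N$ be a product of $k$ kernel bundles with $\lambda^a_i\geq2$ for all $a$. Primes indicate that each $\lambda^a$ is replaced by $\lambda^a-\ep_i$. We write $N^{(e)}$ for any product obtained from $N'$ by deleting $e$ factors. Thus $(\wedge^kM_\lambda)^{(e)}=\wedge^{k-e}M_{\lambda-\ep_i}$.

Let $\cC$ be a vector bundle, $q\geq2$, and $\xi$ a nonzero linear form on $H^q(N\otimes\cC)$. We regard $\xi$ as a form on the cohomology of the full tensor product, alternating in each group of factors. Given a partition $\{1,\ldots,k\}=I\sqcup J$, multiplication by $t$ in the factors of $I$ pulls $\xi$ back to a form $\xi_t$ on $H^q(M'_I\otimes M_J\otimes\cC)$, polynomial of degree $|I|$ in $t$. Choose $J$ of least cardinality such that $\xi_t$ is not identically zero. We call $e=|J|$ the \emph{level} of $\xi$.

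\begin{lem}\label{level}
Let $\xi$ have level $e$.
\begin{itemize}
\item[(1)] Suppose that $M'_{T}\otimes M_{T'}\otimes\cC(\lambda^a-\ep_i)$ is $k$-transverse for all disjoint $T$, $T'$, $\{a\}$. Then $\xi_t$ factors through $H^q(M'_I\otimes\cC)\otimes V_J$. In particular some $H^q(N^{(e)}\otimes\cC)$ is nonzero.
\item[(2)] Let $w\geq e$, and suppose that $M_T\otimes\cC(c)$ is $k$-transverse whenever $c\geq0$ and $|T|+c<w$. Then some $H^q(N^{(e')}\otimes\cC(w-e'))$ with $e'\leq e$ is nonzero.
\end{itemize}
\end{lem}
\begin{proof}
All constructions commute with permutations of equal factors, so we argue with the full tensor product $N$ and take alternating parts at the end.

(1) Take $a\in J$ and put $\cG=M'_I\otimes M_{J\setminus a}\otimes\cC$. By hypothesis we have an exact sequence
$$H^{q-1}(\cG(\lambda^a))\to H^q(\cG\otimes M_{\lambda^a})\to H^q(\cG)\otimes V_{\lambda^a}\to0.$$
If $q>2$, the first group is zero. If $q=2$, the pull-back of $\xi_t$ to the first group vanishes on $tH^1(\cG(\lambda^a-\ep_i))$, by the minimality of $J$, and so is zero by transversality. Thus $\xi_t$ descends to a polynomial family on the third group. This family is still killed by multiplication by $t$ in any other factor of $J$, because the last map remains surjective when that factor is lowered. We can therefore remove the elements of $J$ one after another.

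(2) Fix $t$, and let $M=M_\lambda$ be one of the factors, with $V=V_\lambda$. Put $\bar V=V/tV'$ and $\bar M=\ker(\bar V\otimes\cO_D\to\cO_D(\lambda))$. There is a split exact sequence
\begin{equation}\label{restriction}
0\to tV'\otimes\cO_D\to M|_D\to\bar M\to0.
\end{equation}
Let $M^\flat=\ker(M\to\bar M)$. By the snake lemma $M/tM'=\ker(\bar V\otimes\cO_X\to\cO_D(\lambda))$, so we get an exact sequence of vector bundles
\begin{equation}\label{flat}
0\to M'\xrightarrow{\ t\ }M^\flat\to\bar V\otimes\cO(-D)\to0.
\end{equation}
Let $N^\flat$ be the tensor product of the $M^\flat$ and set
$$\cE=N+N^\flat(wD)\subset N(wD).$$
Locally $M=P_0\oplus P_1$ and $M^\flat=P_0\oplus tP_1$, where $P_0|_D=tV'\otimes\cO_D$. Hence a basis tensor of $N$ with $n$ factors in $P_1$ is allowed a pole of order $\max\{w-n,0\}$ in $\cE$. Filter $\cE/N$ by the order of the pole and then by \eqref{restriction}. As $t$ varies, the graded pieces form the sheaves
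$$\bar M_T(c)\otimes V'_{T^c}\otimes f^*\cO_{\check\PP}(c-|T^c|),\qquad c\geq1,\quad|T|+c\leq w,$$
on $\cD$. Tensor them with $\cC$. By \eqref{restriction} and the hypothesis, they have $R^{\geq2}f_*=0$, and their $R^1f_*$ is a quotient of a sum of copies of $\cN(M_T\otimes\cC(c-1))(c-|T^c|)$. This sheaf has no nonzero map to $\cO_{\check\PP}$. Since $R^1f_*$ is right exact on our filtration, $R^{q-1}f_*((\cE/N)\otimes\cC)$ has no such map either. So for general $t$ the form $\xi$ vanishes on the image of $H^{q-1}((\cE/N)\otimes\cC)$, and extends to $H^q(\cE\otimes\cC)$.

Let $F_e\subset N^\flat$ be spanned by the tensors with at most $e$ factors outside $tM'$. Since $M\subset M^\flat(D)$ and $e\leq w$, the map $M'_I\otimes M_J\to\cE$ factors through $F_e(wD)$. As $\xi_t\neq0$, the extended form is nonzero on $H^q(F_e(wD)\otimes\cC)$. By \eqref{flat}, the graded pieces of $F_e(wD)$ are the bundles $M'_{T^c}\otimes\bar V_T(w-|T|)$ with $|T|\leq e$. This proves (2).
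\end{proof}

If $\cC$ is a coefficient with twist $\beta$, the hypothesis of (2) holds whenever
\begin{equation}\label{range}
w\leq\min(\beta+\ep_i)+2.
\end{equation}
Indeed, Lemma \ref{bott}(2) then gives $H^{\geq2}(M_T\otimes\cC(c))=H^{\geq1}(M_T\otimes\cC(c+1))=0$.

\subsection{A vanishing theorem}
\begin{prop}\label{vanishing}
For each integer $K\geq1$ there is $d(K)$, independent of $X$, such that the following holds for $d\geq d(K)$. Let $N$ be a product of at most $Kd$ kernel bundles with $\min\lambda\geq d$, and let $\cB$ be a coefficient with $\min\beta\geq d/4$. Then $N\otimes\cB$ is $Kd$-transverse in every direction.
\end{prop}
\begin{proof}
For $1\leq h\leq8K$ put $d_h=d-16K(h-1)$. We take $d$ large, so that $d_h\geq d/2$. Consider the following statements, for all $X$ and all products $N$ of at most $Kd$ kernel bundles with $\min\lambda\geq d_h$:
\begin{itemize}
\item[$(V_h)$] $H^{\geq2}(N\otimes\cB)=0$ if $\min\beta\geq hd/8$;
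\item[$(W_h)$] $N\otimes\cB$ is $Kd$-transverse in every direction if $\min\beta\geq(h+1)d/8$.
\end{itemize}
Lemma \ref{bott} gives $(V_{8K})$, and we want $(W_1)$. We may assume that $N$ is a tensor product.

We show that $(V_h)$ implies $(W_h)$. By \eqref{sym},
\begin{equation}\label{three}
H^{\geq3}(N\otimes\cB\otimes S^jR)=0\quad\text{if }\min\beta\geq hd/8,
\end{equation}
so only $H^2$ is in question. Suppose first that $X=Y$ and $\cB=\cO(\beta)$. By \eqref{restriction} and $(V_h)$, the sheaves $R^2f_*\bar M_T(\beta+\ep_i)$ vanish. So $\cN(N(\beta))$ is filtered by quotients of sums of the sheaves $R^1f_*\bar M_T(\beta+\ep_i)\otimes\cO_{\check\PP}(-|T^c|)$. The divisor $D$ is the product $Y$ with $U$ replaced by $U/t$. By Lemma \ref{partition}, for large $d$ the sheaf $R^1f_*\bar M_T(\beta+\ep_i)$ is a sum of bundles $S^\mu(U/t)$ with $\mu_1>2Kd$. By the Borel--Weil theorem,
\begin{equation}\label{BW}
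\mathrm{Hom}(S^\mu(U/t),\cO_{\check\PP}(j))=0\quad\text{for }j<\mu_1.
\end{equation}
Hence $N(\beta)$ is $Kd$-transverse on $Y$.

Next let $X$ be arbitrary and $\cB=\cO(\beta)$. By Lemma \ref{ambient} and \eqref{sym}, it suffices to have $H^q(\widetilde Y,N(\gamma))=0$ when $p\geq1$, $q\geq p+1$ and $\min\gamma\geq\min\beta-2p$. Applying \eqref{peel} $q-2$ times leads to groups $H^2$ with twist at least $\min\beta-2p+(p-1)d/2\geq hd/8$. These vanish by $(V_h)$.

Finally we add the columns one at a time, using
\begin{equation}\label{column}
0\to\wedge^{n+1}R_j\to\wedge^{n+1}U_j\otimes\cO\to\wedge^nR_j(\ep_j)\to0.
\end{equation}
The kernel is a direct summand of a product of two columns twisted by $-2\ep_j$, so the required $H^3$ vanishes by \eqref{three}.

We now show that $(W_{h+1})$ implies $(V_h)$. Suppose that $H^q(N\otimes\cB)\neq0$ with $q\geq2$, and take $w=\lceil d/8\rceil$. Then \eqref{range} holds. The hypothesis of Lemma \ref{level}(1) follows from $(W_{h+1})$ as long as the lowered degrees are at least $d_{h+1}$. Use part (1) of that lemma if the level exceeds $w$, and part (2) otherwise. We obtain $H^q(N^{(e)}\otimes\cB(s))\neq0$ with $e,s\geq0$ and $e+s\geq w$. Do this $16K$ times in each direction. At most $Kd$ factors are deleted in all, so every coordinate of the twist becomes at least $2Kd-Kd$. This contradicts Lemma \ref{bott}(2).
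\end{proof}

\subsection{Lowering the degree}
Put $d_0=\max\{d(250),16\}$. A \emph{state} is a triple $(k,\lambda,\cB)$, where $\cB$ is a coefficient, such that
$$H^2(X,\wedge^kM_\lambda\otimes\cB)\neq0.$$
It is \emph{admissible} if $\min\lambda>d_0$ and $k\leq200\min\lambda$. In that case Proposition \ref{vanishing} applies with $K=250$ and $d=\min\lambda-1$. The twist of $\cB$ is always denoted by $\beta$.

\begin{prop}\label{step}
Let $(k,\lambda,\cB)$ be an admissible state. Let $w\geq2$ satisfy \eqref{range}, or more generally the transversality hypothesis of Lemma \ref{level}(2).
\begin{itemize}
\item[(1)] There is a state $(k-e,\lambda-\ep_i,\cB(s))$ with $e\geq0$, $0\leq s\leq w$ and $e+s\geq w$.
\item[(2)] Suppose that $w=2$, or that $w=3$, $r=1$ and $X=Y$. If we allow one column in direction $i$ to be added to $\cB(s)$, we can also arrange that $e>w$, or $s>0$, or a column is added.
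\end{itemize}
\end{prop}
We call these operations a \emph{$w$-step} and a \emph{refined $w$-step} in direction $i$.
\begin{proof}
Choose a nonzero form $\xi$. If its level exceeds $w$, use Lemma \ref{level}(1), whose hypothesis holds by Proposition \ref{vanishing}. Otherwise use Lemma \ref{level}(2). This proves (1), and it proves (2) unless the level is exactly $w$.

In that case write $M=M_\lambda$, $V=V_\lambda$, $\cG=\wedge^{k-w}M'\otimes\cB$ and $n=w-1$. By Lemma \ref{level}(1), for general $t$ the form $\xi_t$ comes from a nonzero form on $H^2(\cG)\otimes\wedge^wV$. If $H^2(\cG\otimes\wedge^{n-1}R(1))\neq0$, we are done with $e=w$. Otherwise \eqref{column} and Proposition \ref{vanishing} show that the maps
$$H^2(\cG\otimes\wedge^nR\otimes M)\to H^2(\cG\otimes\wedge^nR)\otimes V\to H^2(\cG)\otimes\wedge^nU\otimes V$$
are surjective. The multiplication map $\wedge^nU\otimes V'^{\otimes n}\to\wedge^nV$ is also surjective. This is clear for $n=1$. For $n=2$ it holds because the $2\times2$ minors generate the ideal of the diagonal in $\PP(U)\times\PP(U)$.

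Hence some $v\in V'^{\otimes n}$ gives a map $\wedge^nR\to\wedge^nM$ along which $\xi$ pulls back to a nonzero form of level at most $1$ on $H^2(\wedge^{k-n}M\otimes\cC)$, where $\cC=\cB\otimes\wedge^nR$. Now $\cC(1)$ is a coefficient, and Lemma \ref{bott}(2) gives $H^{\geq2}(M_T\otimes\cC(c))=H^{\geq1}(M_T\otimes\cC(c+1))=0$ for $|T|\leq1$ and $c\geq0$. So Lemma \ref{level}(2) applies with $2$ in place of $w$. It yields a state $(k-n-e',\lambda-\ep_i,\cC(2-e'))$ with $e'\leq1$. Here a column has been added, $e=n+e'$ and $s=1-e'$.
\end{proof}

\begin{lem}\label{transfer}
Let $(k,\lambda,\cB)$ be an admissible state whose columns have height $1$.
\begin{itemize}
\item[(1)] It remains a state if we delete columns, or replace $\beta$ by $\beta'$ with $0\leq\beta'\leq\beta$.
\item[(2)] It is also a state on $Y$.
\end{itemize}
\end{lem}
\begin{proof}
(1) By \eqref{column} with $n=0,1$, it suffices that $H^3(\wedge^kM_\lambda\otimes R_j^{\otimes(n+1)}\otimes\cB_0)=0$ for every coefficient $\cB_0$. This follows from \eqref{peel}, Lemma \ref{bott}(2) and Proposition \ref{vanishing}.

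(2) By Lemma \ref{ambient} we need $H^{2+p}(\widetilde Y,\wedge^kM_\lambda\otimes\cB(-\nu))=0$ for $p\geq1$ and $|\nu|\leq2p$. Apply \eqref{peel} $p$ times. The groups $H^{2+p-s}(\cB(s\lambda-\nu))$ with $0\leq s<p$ vanish by Lemma \ref{bott}(1), because the sum there is at most $2(p-s)$. The groups $H^2(M_I\otimes\cB(p\lambda-\nu))$ vanish by Proposition \ref{vanishing}.
\end{proof}

\section{Reduction to surfaces}
A state with many columns restricts to a state on a small linear subvariety of $Y$. This gives the exact constants in Theorem \ref{main}.

\begin{prop}\label{surface}
Let $m\geq6$ and $\lambda=(m,\ldots,m)$. Let $\cB$ be a coefficient on $Y$ with $c_j$ columns in direction $j$. Then $H^2(Y,\wedge^kM_\lambda\otimes\cB)=0$ in each of the following cases:
\begin{itemize}
\item[(1)] $r=1$, $c_1\geq9km$, $\beta_1\leq m/2$ and $k<3m+\beta_1$;
\item[(2)] $r\geq2$, $c_1,c_2\geq4km$, $\beta_1,\beta_2\leq m/2$, $\beta_j\geq km$ for $j\geq3$, and $k<4m+\beta_1+\beta_2$.
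\end{itemize}
\end{prop}
\begin{proof}
We may assume $k\geq1$. The product of the columns in direction $j$ is a sum of bundles $S^\gamma R_j(\gamma_0\ep_j)$, where $\gamma_0=c_j\geq\gamma_1$. Fix one summand for each $j$, and choose an integer $\rho=\rho_j$ as follows. For $j\geq3$ take $\rho=1$. For the other $j$, put $w=3$ in case (1) and $w=2$ in case (2). Since $\sum_{a\geq1}\gamma_a\leq(w-1)c_j$, we have $\gamma_0-\gamma_w\geq c_j/w$. Choose $1\leq\rho\leq w$ with $\gamma_{\rho-1}-\gamma_\rho\geq c_j/w^2\geq km$.

Let $\Gamma$ be the product of the Grassmannians of rank $\rho_j$ quotients of the $U_j$, with tautological sequences $0\to\Sigma_j\to U_j\otimes\cO\to\cQ_j\to0$. Let $g\colon Z\to\Gamma$ be the fibre product of the $\PP(\cQ_j)$. By the Borel--Weil theorem, our summand of $\cB$ is the total direct image under $Z\to Y$ of
$$\cF=\cO(\beta)\otimes\bigotimes_j\Big(S^{(\gamma_1,\ldots,\gamma_{\rho-1})}(R_j/\Sigma_j)(\gamma_0\ep_j)\otimes S^{(\gamma_\rho,\gamma_{\rho+1},\ldots)}\Sigma_j\Big).$$
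Resolve $\wedge^kM_\lambda$ on the right by the bundles $\wedge^{k-p}V_\lambda\otimes\cO(p\lambda)$. Then $Rg_*(\wedge^kM_\lambda\otimes\cF)$ is represented by a complex of homogeneous bundles
$$\wedge^{k-p}V_\lambda\otimes\bigotimes_j\Big(S^{(\gamma_0+\beta_j+pm,\gamma_1,\ldots,\gamma_{\rho-1})}\cQ_j\otimes S^{(\gamma_\rho,\gamma_{\rho+1},\ldots)}\Sigma_j\Big).$$
The first factor is polynomial of degree at most $km$ in each $U_j$. By the choice of $\rho$, all composition factors have dominant weight, so they have no higher cohomology on $\Gamma$. It thus suffices to prove that $H^2(F,\wedge^kM_\lambda\otimes\cF)=0$ on a fibre $F=\prod_j\PP^{\rho_j-1}$ of $g$.

This is clear unless $F$ is $\PP^2$ in case (1), or $\PP^1\times\PP^1$ in case (2). On such a surface $\cF(-\beta)$ is globally generated, and $M_\lambda$ is the sum of a trivial bundle and the kernel bundle $M_F$ of $\cO_F(\lambda)$. So we need $H^2(\wedge^{k'}M_F(\beta))=0$ for $k'\leq k$. With $n=\mathrm{rank}\,M_F$, this group is dual to $H^0(\wedge^{n-k'}M_F\otimes\omega_F(\lambda-\beta))$. By Green's vanishing theorem \cite[Theorem 3.a.1]{G1}, it is zero when $n-k'\geq h^0(\omega_F(\lambda-\beta))$. Finally, $n-h^0(\omega_F(\lambda-\beta))$ is at least $3m-1+\beta_1$ on $\PP^2$, and at least $4m-1+\beta_1+\beta_2$ on $\PP^1\times\PP^1$.
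\end{proof}

\section{Syzygies of rational homogeneous varieties}
We fix the absolute constants
$$C=5000,\qquad m=100\max\{d_0,C\},\qquad l_0=100m^2.$$
Let $L=\cO(\lambda)$ be as in Theorem \ref{main}, so that $\min\lambda\geq l\geq l_0$. The Koszul sequences give
$$H^1(\wedge^iM_L\otimes L^{\otimes h})\simeq H^2(\wedge^{i+1}M_L\otimes L^{\otimes(h-1)}).$$
For $h\geq2$ and $i<4l$ this vanishes by Proposition \ref{vanishing}. By \eqref{criterion}, it remains to exclude states $(k,\lambda,\cO)$ with $k<3l$, or with $k<4l$ when $X=G/B$.

\begin{lem}\label{alltwists}
Let $a\geq m$. There is no state with $k\leq5a$, $\min\lambda\geq a/20$ and $\min\beta\geq C$.
\end{lem}
\begin{proof}
Make $\lceil a/500\rceil$ $C$-steps in each direction. Throughout $\min\lambda\geq a/40$, so the states are admissible. At the end $\min\beta\geq10a-5a\geq k$, contrary to Lemma \ref{bott}(2).
\end{proof}

\subsection{Arbitrary parabolic subgroups}
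\begin{proof}[Proof of Theorem \ref{main}(1)]
Suppose that $(k,\lambda,\cO)$ is a state with $k<3l$. By $2$-steps and Lemma \ref{transfer}(1) we may assume that $\lambda=(l,\ldots,l)$. Since $M_\lambda$ and $M_L$ differ by a trivial summand, we get a state $(k,l,\cO)$, with possibly smaller $k$, for the choice $r=1$, $A_1=\cO(1,\ldots,1)$. By Lemma \ref{transfer}(2) it is a state on $\PP(H^0(A_1))$.

On this projective space we make refined $3$-steps. When the degree has dropped to $a\geq m$, we have $k<3a+\beta$. The twist grows by at most $3$ in a step, so by Lemma \ref{alltwists} it never reaches $C$. Thus all states are admissible, and we arrive at degree $m$ with $\beta<C$ and $k<3m+\beta$.

Over the $l-m$ steps we have $\sum e\leq3l$ and $\sum s<C$. So at most $C$ steps have $s>0$, and at most $3m+C$ have $e>3$. The final coefficient therefore has at least $l-4m-2C\geq9km$ columns. This contradicts Proposition \ref{surface}(1).
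\end{proof}

\subsection{Complete flag varieties}
Now let $X=G/B$. We may assume $r\geq2$. The ambient product $Y$ usually has nonlinear syzygies with $k=3l$, coming from its planes. To exclude them on $X$ we use the $\mathbb P^1$-bundle $\pi\colon X=\PP(E)\to X'$ attached to a node, say the node $1$. Here $E=\pi_*A_1$, and
$$\Delta=\det E=\cO\Big(\sum_{j\neq1}\kappa_j\ep_j\Big),\qquad\kappa_j=-\langle\alpha_1,\alpha_j^\vee\rangle\in\{0,1,2,3\}.$$

\begin{lem}\label{fibre}
Let $a\geq m$, $\lambda_1\geq1$ and $\beta_1\geq0$. Suppose that $\lambda_j\geq a$ and $\beta_j\geq C$ for $j\neq1$. Then $M_\lambda^{\otimes n}(\beta)$ is $k$-transverse in direction $1$ for $n<100$ and $k\leq7a/5$.
\end{lem}
\begin{proof}
For $\mu\in\mathbb Z^r$ write $\hat\mu=\mu-\mu_1\ep_1$. We first reduce to line bundles. The exact sequence
$$0\to M_{\hat\lambda}\otimes V_{\lambda_1\ep_1}\to M_\lambda\to M_{\lambda_1\ep_1}(\hat\lambda)\to0$$
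reduces us to the bundles $M_{\hat\lambda}^{\otimes(n-n_1)}\otimes M_{\lambda_1\ep_1}^{\otimes n_1}(\gamma)$ with $\gamma=\beta+n_1\hat\lambda$. Resolve them by \eqref{koszul}. We must show that
\begin{equation}\label{goal}
H^{q+p}(N_0(\gamma)\otimes S^jR_1)=0\qquad(q\geq2,\ p\geq0,\ j\leq k+1),
\end{equation}
where $N_0$ is a tensor product of $n+p$ of the bundles $R_1,\ldots,R_r$, with exactly $n_1$ factors $R_1$ if $p=0$. By \eqref{sym}, it is enough that $H^{q+p}(N_0(\gamma))$ and $H^{q+p-1}(N_0(\gamma+\ep_1))$ vanish. For $p\geq100$ they do, by Lemma \ref{bott}(1).

Let $p<100$. The weights of a fundamental representation have coordinates of absolute value at most $6$. So $N_0(\gamma)$ is filtered by line bundles $\cO(\mu)$ with all $\mu_j\geq\gamma_j-1200$. If $\mu_1\geq-1$, such a bundle has no higher cohomology. If $\mu_1\leq-2$, its only direct image is
\begin{equation}\label{direct}
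R^1\pi_*\cO(\mu)=S^{-\mu_1-2}E\otimes\Delta^{\mu_1+1}(\hat\mu).
\end{equation}
This has no higher cohomology, since the coordinates of $\Delta^{\mu_1+1}(\hat\mu)$ are at least $\gamma_j-4800\geq n_1a$. Hence $H^{\geq2}(\cO(\mu))=H^{\geq2}(\cO(\mu+\ep_1))=0$, and \eqref{goal} holds unless $p=0$ and $q=2$. If moreover $n_1\leq2$, then $H^1(N_0(\gamma+\ep_1))=0$ by Lemma \ref{bott}(1). So it remains to prove that $\cO(\mu)$ is $k$-transverse when $n_1\geq3$.

Suppose first that all $\kappa_j\leq2$. We may assume that $\mu_1=-s-3$ with $0\leq s<1200$, as otherwise $\cN(\cO(\mu))=0$. The line bundle $\Theta=\Delta^{-s-1}(\hat\mu)$ on $X'$ has coordinates at least $3a$. By \eqref{direct}, multiplication by $t\in U=U_1$ on $H^1(\cO(\mu))$ is, up to a nonzero scalar, the map
$$\iota\colon H^0(S^{s+1}E\otimes\Delta^{-1}\otimes\Theta)\to H^0(S^sE\otimes\Theta)$$
given by the derivation $u\mapsto t\wedge u$. For $u\in U$ and $\phi\in H^0(S^sE\otimes\Theta\otimes\Delta^{-s-1})$ we have
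$$(t\wedge u)^{s+1}\phi=\iota\Big(\sum_{b=0}^s\frac{(-1)^b}{(b+1)!}\,(t\wedge u)^{s-b}\,u^{b+1}\,\iota^b\phi\Big).$$
Put $x=\lfloor3a/2\rfloor$. Then $\Theta\otimes\Delta^{-x}$ is nef, and the multiplication
$$S^{(x,x)}U\otimes H^0(S^sE\otimes\Theta\otimes\Delta^{-x})\to H^0(S^sE\otimes\Theta)$$
is surjective, because it is nonzero and its target is an irreducible $G$-module. Here $S^{(x,x)}U$ is the degree $x$ part of the Pl\"ucker ring of rank $2$ quotients of $U$. A nonzero map $\cN(\cO(\mu))\to\cO_{\check\PP}(j)$ thus gives a nonzero family of linear forms on $S^{(x,x)}U$, of degree $j$ in $t$, that vanish on the $(s+1)$-th power of the ideal $(t\wedge U)$. Multiply this family by as many factors $t\wedge u_1,\ldots,t\wedge u_b$ as is possible without making it identically zero. Then $b\leq s$, and we obtain a nonzero map $S^{(x-b,x-b)}(U/t)\to\cO_{\check\PP}(j+b)$. By \eqref{BW}, $j\geq x-2s>7a/5$, as required.

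Suppose now that some $\kappa_j=3$. By the K\"unneth formula we may assume that $G=G_2$, so that $X'$ is the quadric of dimension $5$. The module $\bigoplus_{b\geq0}H^0(E(b))$ has a linear resolution over the coordinate ring of $X'$, because it is a strand of the bigraded Koszul algebra $\mathsf A$ \cite[Corollary 2.5]{Bl}. So $M_E=\ker(U\otimes\cO_{X'}\to E)$ has a resolution whose $p$-th term is a sum of copies of $\cO(-1-p)$. Since $\dim X'=5$, it follows that $M_E^{\otimes y}\otimes S^sE(b)$ has no higher cohomology when $b\geq y+4$.

Now $R_1$ is an extension of $\pi^*\Delta(-\ep_1)$ by $\pi^*M_E$. Hence $S^jR_1(\mu)$ is filtered by the bundles $\pi^*(S^{j-z}M_E\otimes\Delta^z)(\mu-z\ep_1)$. Their direct images under $\pi$ have the form $S^{j-z}M_E\otimes S^sE(b)$ with $b\geq3a\geq j+4$. Therefore $H^{\geq2}(S^jR_1(\mu))=0$.
\end{proof}

\begin{lem}\label{onenode}
Let $a\geq m$. There is no state on $G/B$ with $k\leq4a+3C$, $\min\lambda\geq a$, and $\beta_j\geq C$ for all but at most one $j$.
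\end{lem}
\begin{proof}
Say $\beta_j\geq C$ for $j\neq1$. Delete the columns by Lemma \ref{transfer}. We make steps in direction $1$ only, keeping $\lambda_1\geq a/20$. So all states are admissible, and $\beta_1<C$ throughout by Lemma \ref{alltwists}. By \eqref{range} we can make $\lceil9a/10\rceil$ $3$-steps, after which $k\leq13a/10+4C\leq7a/5$. By Lemma \ref{fibre} we can then make $\lceil a/50\rceil$ $100$-steps. These lead to $k\leq7a/5-2a+C<0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Suppose that there is a state with $k<4l$ and $\min\lambda\geq l$. By $2$-steps we may assume that $\lambda=(l,\ldots,l)$. Call a direction $j$ \emph{active} while $\beta_j<C$. We proceed in rounds, each consisting of one refined $2$-step in every active direction. Between rounds, the active directions have a common degree $\lambda_j=a$, and the other degrees are at least $a$. Since $e+s\geq2$ in each step, every set $\Lambda$ of active directions satisfies
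\begin{equation}\label{count}
0\leq k<4l-\sum_{j\in\Lambda}\big(2(l-a)-\beta_j\big).
\end{equation}
While two directions are active, this gives $k<4a+2C$, so the states of the next round are admissible if $a>m$. By Lemma \ref{onenode}, at least two directions are active at the start and after each round. So we reach $a=m$ with two active directions, say $1$ and $2$, and
$$k<4m+\beta_1+\beta_2\leq5m.$$

Among the $2(l-m)$ steps of these rounds in directions $1$ and $2$, at most $2C$ have $s>0$ and at most $4m+2C$ have $e>2$. So each of these directions has at least $l-5m-4C\geq4km$ columns.

By \eqref{count}, three directions can be active only when $a\geq l/3-C/2$. Hence $\lambda_j\geq l/4$ for $j\geq3$. Lower these degrees to $m$ by $2$-steps. This does not increase $k$, and it leaves $\beta_1$, $\beta_2$ and the columns unchanged. Afterwards $\beta_j\geq2(l/4-m)-5m\geq km$ for $j\geq3$. By Lemma \ref{transfer}(2) we have a state on $Y$, and this contradicts Proposition \ref{surface}(2).
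\end{proof}

\subsection{Optimality}
\begin{proof}[Proof of Corollary \ref{exact}]
Let $L=H^{\otimes l}$. In case (1) take the two given nodes. In case (2) take two nonadjacent nodes, which exist since the rank is at least $3$. The orbit $F$ of the base point under the corresponding Levi subgroup is $\PP^2$ with $L|_F=\cO(l)$, or $\PP^1\times\PP^1$ with $L|_F=\cO(l,l)$. The Koszul complex of $(F,L|_F)$ is a direct summand of that of $(X,L)$. Indeed, in each degree it consists of the weight spaces whose weights differ from the extremal weight by a combination of the two simple roots. Now $\cO_{\PP^2}(l)$ fails $(N_{3l-2})$ by \cite{OP}, and $\cO_{\PP^1\times\PP^1}(l,l)$ fails $(N_{4l-2})$ by \cite{GP}. Together with Theorem \ref{main}, this proves the corollary.
\end{proof}

\end{document}
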